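\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\title[Embeddings of non-orientable $4$-manifolds into $6$-space]
{Embeddings of non-orientable\\ $4$-manifolds into $6$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\bw}{\overline{w}}
\renewcommand{\setminus}{\smallsetminus}
\begin{document}

\begin{abstract}
We show that a closed non-orientable smooth $4$-manifold embeds into
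$\R^6$ if and only if its second normal Stiefel-Whitney class vanishes.
Together with the theorem of Cappell and Shaneson on orientable
manifolds, this solves the embedding problem for closed $4$-manifolds
in $6$-space. The proof consists in removing the double points of a
suitable singular Seifert surface. We also show that, for every $n$
divisible by four, a closed $n$-manifold which immerses into
$\R^{2n-3}$ embeds into $\R^{2n-2}$. Consequently the conjecture that
closed $n$-manifolds embed into $\R^{2n-\alpha(n)+1}$ holds for all
$n$ divisible by four with binary digit sum $\alpha(n)=3$.
\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}

By Whitney's theorem every $4$-manifold embeds into $\R^8$. In lower
dimensions the normal characteristic classes give necessary conditions
for embeddability, but for $4$-manifolds the metastable theory is not
available to show that they suffice. The subject of this paper is the
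following question:
{\it Which closed $4$-manifolds can be embedded into $\R^6$?}
For non-orientable manifolds this is the lowest dimension to be
considered, since a closed hypersurface of $\R^5$ is orientable.

\smallskip
\noindent{\it History.}\ \par
Cappell and Shaneson \cite{c-s} showed that a closed {\it orientable}
$4$-manifold embeds into $\R^6$ if and only if it is spin and has
signature zero; see also Ruberman \cite{ruberman}. Embeddability into
$\R^7$ is understood for all closed $4$-manifolds: by a theorem of Fang
\cite{fang}, it is decided by the third normal Stiefel-Whitney class.
A summary of these results can be found in \cite{sk2}. To our
knowledge, the case of non-orientable manifolds in $\R^6$ has remained
open.

The question is the case $n=4$ of the embedding problem for
$n$-manifolds in $\R^{2n-2}$. Let $\alpha(n)$ be the number of ones in
the binary expansion of $n$. Cohen \cite{cohen} proved that every closed
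$n$-manifold, $n>1$, immerses into $\R^{2n-\alpha(n)}$, and the
{\it embedding conjecture} predicts an embedding into
$\R^{2n-\alpha(n)+1}$. This is classical for $\alpha(n)\le2$, and the
next case, $\alpha(n)=3$, concerns $\R^{2n-2}$. Sufficient conditions
for embeddability into $\R^{2n-2}$ were found by Bausum \cite{bausum}
and Thomas \cite{thomas}. For $n$ divisible by four they cover, for
example, the orientable manifolds with $\alpha(n)\ge5$
(see \cite[Theorem~2.3]{sk1}).

Our method is taken from the work of Saeki, Sz\H{u}cs and Takase
\cite{sst} on $3$-manifolds in $5$-space. Following Ekholm and
Sz\H{u}cs \cite{e-s}, they allow a Seifert surface to be singular, and
compare the count of its singularities with an invariant of its
intersection form. They construct embeddings by choosing the abstract
Seifert surface first, with a spine of small dimension
\cite[Theorem~3.8]{sst}, a device which goes back to Hirsch
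\cite{hirsch2}. In our situation the spine has dimension three, so
that general position leaves double points in $\R^6$. We express their
number through intersection forms with finite coefficients, and then
find a Seifert surface for which all these forms vanish.

\smallskip
\noindent{\it The results are as follows.}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}
\begin{enumerate}
\item
In Section~\ref{sect:double}, we give a criterion for a
$6$-dimensional handlebody with handles of index at most three to
embed into $\R^6$ (Proposition~\ref{prop:emb}).
\item
In Section~\ref{sect:seifert}, we construct a $5$-manifold bounded by
the given $4$-manifold whose thickening satisfies this criterion.
\item
In Section~\ref{sect:main}, we deduce the main result.
\vspace{2mm}

\noindent{\bf Theorem~\ref{thm:main}.}
{\it A closed connected non-orientable $4$-manifold $M$ embeds into
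$\R^6$ if and only if $w_2(M)+w_1(M)^2=0$. In this case there is an
embedding which bounds an embedded Seifert surface.}
\vspace{2mm}

\noindent
It follows that a closed $4$-manifold, orientable or not, embeds into
$\R^6$ if and only if it immerses into $\R^5$. It also follows that
the signature obstruction disappears on taking a connected sum with a
non-orientable manifold (Corollary~\ref{cor:k3}). Topological
manifolds are treated in Theorem~\ref{thm:top}.
\item
In Section~\ref{sect:high}, we extend the passage from immersions to
embeddings to higher dimensions.
\vspace{2mm}

\noindent{\bf Theorem~\ref{thm:high}.}
{\it Let $n$ be a positive multiple of four. If a closed $n$-manifold
immerses into $\R^{2n-3}$, then it embeds into $\R^{2n-2}$.}
\vspace{2mm}

\noindent
This proves the embedding conjecture in the infinitely many dimensions
$n=28,44,52,56,\dots$ with $4\mid n$ and $\alpha(n)=3$
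(Corollary~\ref{cor:conj}).
\end{enumerate}

Manifolds and embeddings are smooth, except in Theorem~\ref{thm:top}.
We write $w$ for the first Stiefel-Whitney class and $\bw_i$ for the
normal Stiefel-Whitney classes, so that $\bw_2=w_2+w^2$. For an
abelian group $G$, the symbol $G^w$ denotes the coefficients $G$
twisted by $w$. Corners are rounded without mention.

\section{Double points of singular Seifert surfaces}\label{sect:double}

A Seifert surface of a $4$-manifold in $\R^6$ has dimension five. It
is convenient to replace it by its tubular neighbourhood, so in this
section we deal with $6$-manifolds. The argument is a form of van
Kampen's obstruction theory \cite{vk}.

\begin{proposition}\label{prop:emb}
Let $V$ be a compact connected spin $6$-manifold built from handles of
index at most $3$. Suppose that the intersection form on $H_3(V;\Z_m)$
is zero for every $m\ge2$. Then $V$ embeds into $\R^6$.
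\end{proposition}

We begin by constructing an immersion. Let $V_2$ be the union of the
handles of index at most $2$. Being spin, it is parallelisable, and so
it immerses into $S^6$ preserving the orientation \cite{hirsch1}. By
general position we may assume that the immersion is injective on a
$2$-dimensional spine. After shrinking $V_2$ towards the spine, we
have $V_2\subset S^6$.

Put $X=S^6\setminus\Int V_2$. By general position and Alexander
duality, $X$ is $2$-connected and
$$\pi_3(X)\cong H_3(X;\Z)\cong H^2(V_2;\Z).$$
Hence the attaching spheres of the $3$-handles bound generically
immersed $3$-discs $D_1,\dots,D_r$ in $X$. Add a local double point to
$D_i$, if necessary, to make the number of its double points even.
Since $3$ is odd and $X$ is simply connected, the Whitney trick then
makes each $D_i$ embedded. Different discs may still meet. As
$\pi_2(O(3))=0$, the framing of each attaching sphere extends over its
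disc. We obtain an immersion
$$g:V\looparrowright S^6$$
which embeds $V_2$, and embeds each $3$-handle into $X$.

Let $A$ be the free abelian group on the $3$-handles $h_1,\dots,h_r$,
and let $\partial:A\to H_2(V_2;\Z)$ be the boundary homomorphism.

\begin{definition}
The {\it double point form} of $g$ is the alternating form $d$ on $A$
given by the intersection numbers $d(h_i,h_j)=D_i\cdot D_j$ for
$i\ne j$.
\end{definition}

If $x\in A$ and $\partial x$ is divisible by $m$, then the
corresponding combination of cores can be completed by a chain in
$V_2$ to a cycle modulo $m$. We denote any such cycle in $V$ by
$\hat x$.

\begin{lemma}\label{lem:formula}
If $\partial x$ and $\partial y$ are divisible by $m$, then
$$d(x,y)+\hat x\cdot\hat y\equiv0\pmod m.$$
\end{lemma}

\begin{proof}
Use the cores of the handles for $\hat x$ and parallel copies of them
for $\hat y$, and put the two cycles in general position. The
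intersection points of $g(\hat x)$ and $g(\hat y)$ in $V_2$ contribute
$\hat x\cdot\hat y$, and those in $X$ contribute $d(x,y)$. The total is
zero, because $H_3(S^6;\Z_m)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:emb}]
Let $\phi:A\to\Hom(H_2(V_2;\Z),\Z)$ be any homomorphism. Each
$\phi(h_i)$ is given by the linking numbers with a $3$-sphere in $X$.
Add this sphere to $D_i$. Two closed cycles in $X\subset S^6$ have
intersection number zero, so $d(x,y)$ changes, up to an overall sign,
by
\begin{equation}\label{eq:change}
\phi(x)(\partial y)-\phi(y)(\partial x).
\end{equation}

The group $H_2(V_2;\Z)$ is free. Choose a basis $x_1,\dots,x_r$ of $A$
such that $\partial x_i=m_iy_i$, where $m_i\ge0$ and the $y_i$ with
$m_i\ne0$ form part of a basis of $H_2(V_2;\Z)$. By
Lemma~\ref{lem:formula} and the hypothesis, $d(x_i,x_j)$ is divisible
by every common divisor of $m_i$ and $m_j$. Thus it lies in the ideal
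$(m_i,m_j)$.

Suppose that $i\neq j$ and $m_j\ne0$. Let $\phi$ send $x_i$ to the
coordinate function of $y_j$, and the other basis elements to zero.
Then \eqref{eq:change} alters $d(x_i,x_j)$ by $\pm m_j$ and does not
affect any other pair of basis elements. By repeating such changes, we
arrange that $d=0$.

Now $D_i\cdot D_j=0$ for all $i\ne j$, and the Whitney trick in $X$
makes the discs embedded and mutually disjoint. The resulting map $g$
is an embedding. It is not onto, since $V$ has non-empty boundary.
\end{proof}

\section{Choosing the Seifert surface}\label{sect:seifert}

In this section $M$ is a closed connected non-orientable $4$-manifold
with $\bw_2(M)=0$.

\begin{definition}\label{dfn:adm}
A compact connected $5$-manifold $W$ with $\partial W=M$ is
{\it admissible} if
\begin{itemize}
\item[(a)] $w_2(W)+w^2=0$,
\item[(b)] $w:\pi_1(W)\to\Z_2$ is an isomorphism, and
\item[(c)] the homomorphism $\pi_2(W)\to H_2(W,M;\Z_2)$ is zero.
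\end{itemize}
\end{definition}

\begin{lemma}\label{lem:exist}
There exists an admissible $W$.
\end{lemma}

\begin{proof}
The manifold $M$ has a $\mathrm{Pin}^-$ structure, that is, a spin
structure on $TM\oplus\det TM$. Since $\Omega_4^{\mathrm{Pin}^-}=0$
(see \cite{abp,k-t}), it bounds a connected $\mathrm{Pin}^-$ manifold
$W$. The kernel of $w$ has index two in $\pi_1(W)$ and is therefore
finitely generated. We kill it by surgery on circles, with framings
compatible with the $\mathrm{Pin}^-$ structure. This gives (a) and (b).

Suppose that (c) fails. Then there is an embedded $2$-sphere
$S\subset\Int W$ which is non-zero in $H_2(W,M;\Z_2)$. Its normal
bundle is trivial by (a). Put $W_\circ=W\setminus(S\times\Int D^3)$ and
$W'=W_\circ\cup(D^3\times S^2)$. Then $W'$ again satisfies (a) and (b).

By duality, some class in $H_3(W;\Z_2)$ has odd intersection number
with $S$. In other words,
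$H_3(W;\Z_2)\to H_3(W,W_\circ;\Z_2)\cong\Z_2$ is onto. Since
$H_2(W,W_\circ;\Z_2)=0$, we get $H_2(W_\circ;\Z_2)\cong H_2(W;\Z_2)$,
and hence
$$H_2(W';\Z_2)\cong H_2(W;\Z_2)/\langle[S]\rangle.$$
The dimension has decreased, so (c) is reached after finitely many
surgeries.
\end{proof}

\begin{lemma}\label{lem:cup}
Let $W$ be admissible and $m\ge2$. For any
$\xi,\eta\in H^2(W,M;\Z_m^w)$ we have
$$\xi\smile\eta=0\in H^4(W,M;\Z_m).$$
\end{lemma}

\begin{proof}
By (b) and duality,
$$H^4(W,M;\Z)\cong H_1(W;\Z^w)=0,\qquad
H^5(W,M;\Z)\cong H_0(W;\Z^w)=\Z_2.$$
Let $B$ denote the Bockstein homomorphism from coefficients modulo $m$
to integer coefficients, twisted or not. Then
$B:H^4(W,M;\Z_m)\to H^5(W,M;\Z)$ is injective. This proves the lemma
for odd $m$.

Let $m$ be even, and let $\rho$ denote reduction modulo $2$. It
suffices to show that
$$\rho B(\xi\smile\eta)=\rho B\xi\smile\rho\eta
+\rho\xi\smile\rho B\eta$$
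is zero. By symmetry we need only consider the first term. Since
$\rho B\xi$ is a relative class, this term depends only on the image of
$\rho\eta$ in $H^2(W;\Z_2)$. By (c), that image vanishes on all
spherical classes. By Hopf's theorem it comes from
$H^2(\pi_1(W);\Z_2)$, and so it is either $0$ or $w^2$.

The class $w^2=\Sq^1w$ is the reduction of a class
$\omega\in H^2(W;\Z)$. Therefore the term in question is either zero or
the reduction of
$$B\xi\smile\omega\in H^5(W,M;\Z^w)\cong\Z.$$
The latter is a torsion element, and hence it is zero as well.
\end{proof}

Let $L=\det TW$, and let $p:V\to W$ be the $D^1$-bundle of $L$.

\begin{lemma}\label{lem:V}
If $W$ is admissible, then $V$ satisfies the hypotheses of
Proposition~{\rm\ref{prop:emb}}.
\end{lemma}

\begin{proof}
We have $TV=p^*(TW\oplus L)$, so $V$ is spin by (a).

Let $\widetilde W$ and $\widetilde M$ be the orientation covers. Then
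$\widetilde W$ is simply connected, $\widetilde M$ is connected, and
$\partial V=\widetilde W\cup_{\widetilde M}p^{-1}(M)$. By van Kampen's
theorem, $\pi_1(\partial V)\to\pi_1(V)=\Z_2$ is an isomorphism. The
universal cover of $V$ is $\widetilde V=\widetilde W\times D^1$, and
$$H_i(\widetilde V,\partial\widetilde V;\Z)\cong
H_{i-1}(\widetilde W,\widetilde M;\Z)=0\quad\text{for }i\le2.$$
Thus $(V,\partial V)$ is $2$-connected. By Wall's theorem \cite{wall},
if $(V,\partial V)$ is $r$-connected and $r\le\dim V-4$, then $V$ has a
handle decomposition relative to $\partial V$ without handles of index
at most $r$. For $r=2$ the dual decomposition has handles of index at
most $3$ only.

Finally, let $x,y\in H_3(V;\Z_m)=H_3(W;\Z_m)$, and let
$\xi,\eta\in H^2(W,M;\Z_m^w)$ be their Poincar\'e duals in $W$. Their
duals in $V$ are $\pm p^*\xi\smile u$ and $\pm p^*\eta\smile u$, where
$u$ is the twisted Thom class of $L$. The product of these classes is
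zero by Lemma~\ref{lem:cup}. Hence $x\cdot y=0$.
\end{proof}

\section{Embeddings of $4$-manifolds into $\R^6$}\label{sect:main}

\begin{theorem}\label{thm:main}
A closed connected non-orientable $4$-manifold $M$ embeds into $\R^6$
if and only if $w_2(M)+w_1(M)^2=0$. In this case there is an embedding
which bounds an embedded Seifert surface.
\end{theorem}

\begin{proof}
If $M\subset\R^6$, then $\bw_2(M)$ is the mod $2$ Euler class of the
normal bundle, and this vanishes because $M$ is null-homologous modulo
$2$ in $\R^6$.

Conversely, suppose that $\bw_2(M)=0$ and take an admissible $W$ by
Lemma~\ref{lem:exist}. By Lemma~\ref{lem:V} and
Proposition~\ref{prop:emb}, its thickening $V$ embeds into $\R^6$. The
zero section gives an embedding of $W$, and hence of $M=\partial W$.
\end{proof}

\begin{corollary}\label{cor:imm}
A closed $4$-manifold embeds into $\R^6$ if and only if it immerses
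into $\R^5$.
\end{corollary}

\begin{proof}
We may assume that $M$ is connected. By \cite{hirsch1}, it immerses
into $\R^5$ if and only if $TM\oplus\det TM$ is stably trivial. For
orientable $M$ this means that $M$ is spin and has signature zero, and
the assertion is the theorem of Cappell and Shaneson \cite{c-s}.

Let $M$ be non-orientable. If it immerses into $\R^5$, then
$\bw_2(M)=0$ and Theorem~\ref{thm:main} applies. If it embeds into
$\R^6$, then by the same theorem it bounds a hypersurface
$W\subset\R^6$. The bundle $TW\oplus\det TW$ is trivial, and so
$TM\oplus\det TM$ is stably trivial.
\end{proof}

Combining Theorem~\ref{thm:main} with \cite{fang}, we see that the
normal Stiefel-Whitney classes determine the least dimension of a
Euclidean space containing a given closed connected non-orientable
$4$-manifold. In particular, this dimension is a homotopy invariant.

The next corollary resembles the phenomenon found for the $3$-torus in
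\cite[Section~6]{sst}.

\begin{corollary}\label{cor:k3}
Let $M$ be a closed connected non-orientable $4$-manifold which embeds
into $\R^6$. Then $M\sharp N$ embeds into $\R^6$ for every closed
connected spin $4$-manifold $N$. This applies to the $K3$ surface,
which does not itself embed into $\R^6$.\qed
\end{corollary}

We denote the Kirby-Siebenmann class by $\ks$.

\begin{theorem}\label{thm:top}
A closed connected non-orientable topological $4$-manifold $M$ has a
locally flat embedding into $\R^6$ if and only if $\bw_2(M)=0$ and
$\ks(M)=0$.
\end{theorem}

\begin{proof}
A locally flat submanifold of codimension two in $\R^6$ has a normal
vector bundle \cite{k-s1}. Hence both conditions are necessary.

Suppose that they hold. For some $r$ the manifold
$M'=M\sharp r(S^2\times S^2)$ is smoothable \cite[Section~8.6]{f-q}.
Take an admissible $5$-manifold bounded by $M'$, and attach $r$
topological $3$-handles to remove the summands $S^2\times S^2$. The
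resulting manifold $W$ has boundary $M$ and satisfies (a) and (b). We
have $H^4(W;\Z_2)\cong H_1(W,M;\Z_2)=0$, so $\Int W$ is smoothable
\cite{k-s2}. The surgeries of Lemma~\ref{lem:exist} take place in the
interior, and thus we can achieve (c) as well.

The $6$-manifold $V$ is smoothable, since $H^4(V;\Z_2)=0$. The proofs of
Lemmas~\ref{lem:cup} and \ref{lem:V} remain valid, with tangent
microbundles in place of tangent bundles. Hence $V$ embeds into
$\R^6$. The zero section $M\subset p^{-1}(M)\subset\partial V$ is
locally flat.
\end{proof}

\section{Manifolds of dimension divisible by four}\label{sect:high}

In this section we prove the following extension of the ``if'' part of
Corollary~\ref{cor:imm}.

\begin{theorem}\label{thm:high}
Let $n$ be a positive multiple of four. If a closed $n$-manifold
immerses into $\R^{2n-3}$, then it embeds into $\R^{2n-2}$.
\end{theorem}

The case $n=4$ has been settled. From now on $n\ge8$, the manifold $M$
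is closed and connected, and $f:M\looparrowright\R^{2n-3}$ is a
self-transverse immersion. Such an $M$ need not bound, so we cannot use
a Seifert surface. However, we are now in the metastable range, and we
can work with the double points of $f$ itself.

We first recall the obstruction to embeddability. Put
$E=(M\times M\times S^\infty)/\Z_2$. This space contains the fibre
$M\times M$ and the subspace $\Delta=M\times\R P^\infty$, which meet
along the diagonal. Let $\lambda$ be the line bundle of the double
cover of $E$, and put $a=w_1(\lambda)$. Let
$\nu=\varepsilon^n-TM$, and let $Z$ be its Thom spectrum. The virtual
bundle $\nu\times\nu$ descends to a virtual bundle $\nu^{(2)}$ over
$E$. We use the following spectra:
\begin{itemize}
\item[$Q$:] the Thom spectrum of
$\nu^{(2)}+(n-3)(\lambda-\varepsilon^1)$ over $E$;
\item[$Q'$:] the part of $Q$ lying over $(M\times M)\cup\Delta$;
\item[$F$:] the Thom spectrum of
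$\nu^{(2)}+(n-2)(\lambda-\varepsilon^1)$ over the pair $(E,\Delta)$.
\end{itemize}
All mod $2$ Thom classes have degree zero and will be denoted by $u$.
Since the sphere bundle of $\lambda$ is homotopy equivalent to
$M\times M$, we have $Q/Q'\simeq\Sigma F$.

The unordered pairs of distinct points with the same image under $f$
form a closed $3$-manifold $D$. The Pontryagin-Thom construction gives
a class $[D]\in\pi_3(Q)$. Let $o(f)\in\pi_2(F)$ be its image.

\begin{theorem}[Haefliger \cite{haefliger}; see also \cite{dax}]
\label{thm:hae}
If $o(f)=0$, then $M$ embeds into $\R^{2n-2}$.\qed
\end{theorem}

\begin{remark}
Haefliger's statement is that $M$ embeds into $\R^N$ if
$2N\ge3(n+1)$ and there is an equivariant map from the complement of
the diagonal in $M\times M$ to $S^{N-1}$. Such a map amounts to a
nowhere zero section of $N\lambda$ over the space of unordered pairs.
In this range of dimensions, the only obstruction to a section is the
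Euler class in twisted stable cohomotopy (see \cite{k-w}). For
$N=2n-2$, Atiyah duality identifies this class with $o(f)$.
\end{remark}

We use the Thom isomorphism to evaluate mod $2$ cohomology classes of
$E$ on the homology of $Q$. The two inclusions into $E$ induce
$$i_*:H_3(Z\wedge Z;\Z)\to H_3(Q;\Z),\qquad
j_*:H_3(\Delta;\Z^a)\to H_3(Q;\Z).$$
We regard $\Z_2$ as a subgroup of $\Q/\Z$, and write $[D]$ also for its
Hurewicz image. The following lemma shows that $o(f)$ can be computed
in homology.

\begin{lemma}\label{lem:c}
For every homomorphism $\chi:\pi_2(F)\to\Q/\Z$, there exist a class
$x\in H^1(M;\Z_2)$ and a homomorphism $c:H_3(Q;\Z)\to\Q/\Z$ such that
\begin{align}
\chi(o(f))&=c([D]),\label{eq:c1}\\
c(i_*z)&=\langle\Sq^2(xu\otimes u),z\rangle
&&\text{for }z\in H_3(Z\wedge Z;\Z),\label{eq:c2}\\
c(j_*z)&=\langle w^2x+awx+ax^2,z\rangle
&&\text{for }z\in H_3(\Delta;\Z^a).\label{eq:c3}
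\end{align}
\end{lemma}

\begin{proof}
Let $I$ be the Brown-Comenetz dual of the sphere spectrum \cite{b-c}.
Then $\chi$ is induced by a map $\Sigma F\to\Sigma^3I$. Since
$\Sigma F$ is $1$-connected, this map lifts to the $1$-connected cover
$J$ of $\Sigma^3I$. There is a cofibre sequence
$$\Sigma H\Z_2\xrightarrow{\ \Sq^2\ }\Sigma^3H\Q/\Z
\longrightarrow J\longrightarrow\Sigma^2H\Z_2.$$

The composite $Q\to\Sigma F\to J\to\Sigma^2H\Z_2$ is a class $atu$,
where $t\in H^1(E;\Z_2)$ vanishes on $\Delta$. The group $H^1(E;\Z_2)$
is spanned by $a$ and the transfers from $M\times M$. The transfers
vanish on $\Delta$ and $a$ does not. Hence $t$ is a transfer, and
$at=0$. Therefore $Q\to J$ lifts to a class
$$c\in H^3(Q;\Q/\Z)=\Hom(H_3(Q;\Z),\Q/\Z),$$
which satisfies \eqref{eq:c1}.

The map $Q'\to J$ is null-homotopic. Hence $c|_{Q'}=\Sq^2(yu)$ for some
$y\in H^1((M\times M)\cup\Delta;\Z_2)$. Adding $\Sq^2(y'u)$ to $c$, with
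$y'\in H^1(E;\Z_2)$, does not change its values on spherical classes.
After such a change, $y$ is pulled back from a class
$x\in H^1(M;\Z_2)$ by the first projections of $M\times M$ and
$\Delta$. This gives \eqref{eq:c2}.

Over $\Delta$, the bundle defining $Q$ is
$\nu+\nu\otimes\lambda+(n-3)(\lambda-\varepsilon^1)$. Since
$n-3\equiv1\pmod4$, its first two Stiefel-Whitney classes are $a$ and
$w^2+aw$. The Cartan formula now gives \eqref{eq:c3}.
\end{proof}

Let $C$ be the integral chain complex of $Z$. Up to chain equivalence,
$C=C_0\oplus C_1\oplus\cdots$, where each $C_r$ has either one generator
$b$, or two generators $b,b'$ with $\partial b'=mb$, $m\ge2$. Let $C_0$
be the summand with $\deg b=0$. It has one generator if $M$ is
orientable, and it has $m=2$ otherwise. Let $T$ be the involution of
$C\otimes C$ exchanging the factors, with the usual signs.

\begin{lemma}\label{lem:H3}
\begin{itemize}
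\item[{\rm(a)}] The kernel of $i_*$ contains $H_3(C_r\otimes C_r)$ for
every $r$, and all classes of the form $z+Tz$.
\item[{\rm(b)}] Every element of $H_3(Q;\Z)$ can be written as
$i_*z+j_*[\gamma\times\R P^2]$, where $\gamma$ is a loop in $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $n-3$ is odd, $H_*(Q;\Z)$ is the homology of the group $\Z_2$ with
coefficients in the complex $C\otimes C$, on which it acts by $-T$. In
particular $i_*(z+Tz)=0$. The summands
$(C_r\otimes C_s)\oplus(C_s\otimes C_r)$ with $r\neq s$ contribute only
to the image of $i_*$. Let $G_r$ be the contribution of $C_r\otimes C_r$
to $H_3(Q;\Z)$. It is computed from a complex with generators
$$e_q\otimes b\otimes b,\qquad e_0\otimes b\otimes b',\qquad
e_q\otimes b'\otimes b'\qquad(q\ge0),$$
where the $e_q$ generate the standard resolution, and terms with $b'$
are omitted if there is no $b'$. We drop the tensor signs.

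If $\deg b\ge2$, then $G_r=0$. If $\deg b=1$, then
$$\partial(e_1bb)=0,\qquad\partial(e_0bb')=\pm m\,e_0bb,\qquad
\partial(e_2bb)=2e_1bb.$$
So $G_r$ is generated by $e_1bb$ and has order at most two. It is zero
if $m$ is odd. If $\deg b=0$, then $\partial(e_3bb)=2e_2bb$. Hence
$G_0=0$ in the orientable case. In the non-orientable case a $3$-cycle
is determined by its coefficient of $e_1b'b'$, and for the boundary of
$e_2b'b'$ this coefficient is $2$.

For $\xi\in H^1(M;\Z_2)$ let $P(\xi)\in H^2(E;\Z_2)$ be its external
square. The class $aP(\xi)$ is additive in $\xi$ and vanishes on the
image of $i_*$. The computation above shows that these classes detect
$\bigoplus G_r$. Thus an element of $H_3(Q;\Z)$ lies in the image of
$i_*$ if and only if all the $aP(\xi)$ vanish on it, and this image
meets each $G_r$ trivially. This completes the proof of (a).

Since $P(\xi)|_\Delta=a\xi+\xi^2$, we have
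$\langle aP(\xi),j_*[\gamma\times\R P^2]\rangle
=\langle\xi,\gamma\rangle$. Every linear function of $\xi$ is obtained
from some loop $\gamma$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $\chi$, $x$ and $c$ be as in Lemma~\ref{lem:c}. Since $\chi$ is
arbitrary, it suffices by Theorem~\ref{thm:hae} to show that
$c([D])=0$. By \eqref{eq:c3}, we have $c(j_*[\gamma\times\R P^2])=0$ for
every loop $\gamma$. Thus, by Lemma~\ref{lem:H3}~(b), $c$ is determined
by $\theta=c\circ i_*$. The image of $\Sq^1$ vanishes on integral
classes, and $\Sq^1(xu)\otimes\Sq^1u=\Sq^1(xu\otimes\Sq^1u)$. So
\eqref{eq:c2} says that $\theta$ is the evaluation of
\begin{equation}\label{eq:theta}
\Sq^2(xu)\otimes u+xu\otimes\Sq^2u.
\end{equation}
By Lemma~\ref{lem:H3}~(a), we have $\theta\circ T=\theta$, and $\theta$
vanishes on each $H_3(C_r\otimes C_r)$. If $x=0$, then $c=0$. Two cases
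remain.

\smallskip
(A) Suppose that $x\ne0$ and $x\ne w$. Then $xu$ is non-zero on
$H_1(C)$. We can choose the splitting of $C$ so that $xu$ is supported
on a single summand $C_1\ne C_0$. Indeed, decompose $H_1(C)$ into cyclic
groups of prime power or infinite order. Among the generators on which
$xu$ is non-zero, take one of least order and subtract it from the
others. If necessary, subtract it also from the generator $b'$ of
$C_0$.

For degree reasons, \eqref{eq:theta} is then supported on the summands
$C_r\otimes C_0$ and $C_1\otimes C_r$ with $r\ne0$. Except for
$C_1\otimes C_1$, each of these is carried by $T$ to a summand outside
this list. Hence $\theta=0$, and so $c=0$.

\smallskip
(B) Suppose that $x=w\ne0$, so that $xu=\Sq^1u$. Modulo the image of
$\Sq^1$, the class \eqref{eq:theta} equals
$$\Sq^2\Sq^1u\otimes u+u\otimes\Sq^3u.$$
Applying $\theta\circ T=\theta$ to $H_3(C\otimes C_0)\cong H_3(Z;\Z_2)$,
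we find $\Sq^2\Sq^1u=\Sq^3u$. In terms of characteristic classes,
\begin{equation}\label{eq:rel}
w^3+w\bw_2=\bw_3=\Sq^1\bw_2+w\bw_2.
\end{equation}
It follows that $\theta(z)=\langle\bw_3\otimes1,z+Tz\rangle$. The mod $2$
transfer $\tr:H_3(E;\Z_2)\to H_3(M\times M;\Z_2)$ vanishes on classes
coming from $\Delta$. Therefore Lemma~\ref{lem:H3}~(b) gives
\begin{equation}\label{eq:tr}
c(z)=\langle\bw_3\otimes1,\tr z\rangle
\quad\text{for all }z\in H_3(Q;\Z).
\end{equation}
In particular $c\circ j_*=0$. On the other hand, \eqref{eq:c3} says
that $c\circ j_*$ is the evaluation of $w^3$. Since
$H_3(\Delta;\Z^a)\to H_3(M;\Z_2)$ is onto, we obtain $w^3=0$. By
\eqref{eq:rel}, also $\Sq^1\bw_2=0$ and $\bw_3=w\bw_2$.

The zero set of the map $(p,q)\mapsto f(p)-f(q)$ on $M\times M$ consists
of the double cover of $D$ and of the diagonal. Along the diagonal, the
cokernel of the differential is the normal bundle of $f$. The total
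homology class of the zeros vanishes, so $\tr[D]$ is the image of
$\bw_{n-3}\frown[M]$ under the diagonal map. By \eqref{eq:tr} and Wu's
formula,
$$c([D])=\langle w\,\bw_2\,\bw_{n-3},[M]\rangle
=\langle\Sq^{-1}(w\bw_2),[M]\rangle,$$
where $\Sq^{-1}$ is the inverse of the total Steenrod square. From
$w^3=0$ and $\Sq^1\bw_2=0$ we get
$$\Sq^{-1}(w\bw_2)=(w+w^2)(\bw_2+\bw_2^2+\bw_2^4+\cdots).$$
The terms have degrees $2^s+1$ and $2^s+2$ with $s\ge1$, and none of
these is a multiple of four greater than $4$. Hence $c([D])=0$.
\end{proof}

\begin{corollary}\label{cor:conj}
If $n$ is divisible by four and $\alpha(n)\ge3$, then every closed
$n$-manifold embeds into $\R^{2n-2}$. In particular, the embedding
conjecture holds for all $n$ divisible by four with $\alpha(n)=3$.
\end{corollary}

\begin{proof}
By Cohen's theorem \cite{cohen}, such a manifold immerses into
$\R^{2n-3}$.
\end{proof}

\begin{remark}
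For $n=2^p+2^q+2^r$ with $p>q>r\ge2$ the dimension $2n-2$ is optimal,
since $\R P^{2^p}\times\R P^{2^q}\times\R P^{2^r}$ has
$\bw_{n-3}\ne0$. Some restriction on $n$ is needed in
Theorem~\ref{thm:high}, because $\R P^5$ immerses into $\R^7$ but does
not embed into $\R^8$ \cite{levine}. Our argument does not decide the
case $\alpha(n)=3$ of the embedding conjecture when $n$ is not
divisible by four.
\end{remark}

\end{document}
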